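\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\wV}{\widetilde V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newenvironment{Dem}[1][Proof]{\par\smallskip\noindent\textbf{\textsf{#1 --}} }{\hfill$\rhd$\par\medskip}

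\begin{document}

\title{Lagrangian chaos in band-limited and steady Gaussian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that homogeneous incompressible Gaussian velocity fields stretch material lines exponentially fast, even when no new randomness enters the field as time goes on. The spatial spectrum is assumed to be bounded below by a power law. For time-dependent fields in dimension $d\geq2$, the Lyapunov spectrum is simple as soon as this bound holds on one interval of time frequencies. The field may thus be band-limited in time, and determined by an arbitrarily short piece of its past. For steady fields in dimension $d\geq3$, the streamlines that escape to infinity form a single ergodic component with a positive Lyapunov exponent. This component fills a positive fraction of space whenever the mean velocity is non-zero. In dimension three it coexists with a positive fraction of bounded streamlines.
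\end{abstract}

\maketitle

\section*{Introduction}

The classical theory of stochastic flows \cite{Kun90} deals with velocity fields that are white in time. With their rough flows, Bailleul and Riedel \cite{BR19} detached the construction of a random flow from martingale calculus. Rough flows driven by stationary noises are random dynamical systems \cite{BRS17}. Bailleul and Catellier \cite{BC17} used rough flows to obtain a Brownian flow as the scaling limit of a steady random field with a strong mean velocity, the model of turbulence of Kesten and Papanicolaou \cite{KP79}. These works leave open the first question about the long time behaviour of a non-Markovian flow: is its top Lyapunov exponent positive? The answer cannot be read from a Brownian limit, since the top exponent is in general only upper semicontinuous under approximation.

\medskip

Batchelor \cite{Bat52} predicted that material lines grow exponentially fast in homogeneous incompressible turbulence. For Brownian flows this follows from the works of Le Jan \cite{LJ85}, Baxendale and Harris \cite{BH86}, Carverhill \cite{Car87} and Baxendale \cite{Bax89}. Carmona, Grishin, Xu and Molchanov \cite{CGXM97} treated Ornstein--Uhlenbeck fields. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP22} treated the stochastic Navier--Stokes equations; see \cite{CZ26} for more degenerate forcings and \cite{DD25} for compositions of independent diffeomorphisms. In all these cases the velocity is white or Markovian, and fresh randomness arrives in every time interval. For equations with additive fractional noise, the regime of a negative exponent is studied in \cite{BG26}.

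A field that is analytic in time receives no fresh randomness. The extreme case is that of a steady field. Since Arnold \cite{Arn65} and H\'enon \cite{Hen66}, a typical steady flow in dimension three is expected to consist of invariant tori immersed in a chaotic sea of positive volume. The exponential separation of the lines of a random field with non-zero mean is also the starting point of the theory of heat transport along magnetic field lines \cite{RR78}. Enciso, Peralta-Salas and Romaniega \cite{EPR23} proved that Gaussian Beltrami fields have invariant tori and horseshoes, but horseshoes have zero volume. Positive exponents on sets of positive volume are known for specially constructed systems, such as those of \cite{BT19,JZ26}. We know of no such result for a steady Gaussian field, nor for one that is band-limited in time.

\medskip

We prove both results here, for homogeneous incompressible Gaussian fields whose spatial spectrum is bounded below by a power law. Theorem \ref{ThmTime} says that the Lyapunov exponents are all distinct, so that the top one is positive, as soon as the lower bound holds on some interval of time frequencies. For a covariance of product form, this covers \emph{every} smooth integrable time correlation. Theorem \ref{ThmSteady} concerns steady fields in dimension at least three. It says that the streamlines that go to infinity form one ergodic component, with a positive exponent. If the mean velocity $U$ is non-zero, and $\sigma^2$ is the variance of the field in the direction of $U$, this chaotic sea occupies a fraction of space at least equal to
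$$
1-\exp\big(-|U|^2/2\sigma^2\big).
$$
In dimension three a positive fraction of the streamlines is bounded as well. Neither theorem involves a small parameter.

\medskip

The proofs take from space the randomness that time does not supply. Sample the Jacobian of the flow along one trajectory at integer times. By a theorem of Ledrappier \cite{Led86}, it suffices to show that one of these matrices keeps a density when all the others are known. We change that matrix by adding a small eddy on the trajectory, in the spirit of Franks' lemma \cite{Fra71}. A band-limited eddy can never be switched off, and its amplitude cannot even decay exponentially in time. It therefore disturbs the particle at each return, and the dynamics may amplify these errors faster than the eddy fades. The main step of this work is to cancel all the errors exactly, with an infinite family of smaller eddies, at a bounded cost in probability. There is room for these eddies because a trajectory does not retrace its own path. In the steady case one eddy is enough. Uniqueness of the chaotic sea then comes from Hopf's argument, combined with a local surgery like that of Burton and Keane \cite{BK89}.

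The method does not reach fields that are analytic in space, such as Beltrami fields, and it gives no numerical lower bound on the exponent. It says nothing about the exponents of the streamlines that do not escape, and we do not know whether escaping streamlines have positive probability when $U=0$.

\medskip

Section \ref{SectionCocycles} contains the setting, the two theorems and the criterion on which they rest. Time-dependent fields are treated in Section \ref{SectionTime} and steady fields in Section \ref{SectionSteady}, which can be read independently of Section \ref{SectionTime}. An elementary extension lemma is proved in the Appendix.

\bigskip

\noindent\textbf{\textsf{Notations.}} The following conventions are in force everywhere.
\begin{itemize}
\item The dimension $d$ is at least $2$. We set $\mathfrak a:=\RR^d\times\mathfrak{sl}_d$, where $\mathfrak{sl}_d$ is the space of traceless matrices. The group $\SL_d$ carries its Haar measure, and a tangent vector $\delta A$ at $A\in\SL_d$ is identified with $\delta A\,A^{-1}\in\mathfrak{sl}_d$.
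\item The symbol $\nabla$ stands for the derivative in space, and upper indices denote coordinates.
\item For a field $\Omega$ of antisymmetric matrices, $(\dv\Omega)^i:=\sum_j\partial_j\Omega^{ij}$ is a divergence-free vector field. For $\xi=(b,a)\in\mathfrak a$ we put
$$
\Omega^{ij}_\xi(y):=\frac{b^iy^j-b^jy^i}{d-1}+\frac{(ay)^iy^j-(ay)^jy^i}{d},\qquad\text{so that}\quad \dv\Omega_\xi(y)=b+ay.
$$
Multiplying $\Omega_\xi$ by a cut-off function gives a compactly supported divergence-free field equal to $b+ay$ on any given ball.
\item The orthogonal projection on $\zeta^\perp$ is denoted by $\Pi(\zeta)$.
\end{itemize}

%------------------------------------------------%
\section{Gaussian flows and flexible cocycles}
\label{SectionCocycles}
%------------------------------------------------%

\subsection{Setting and main results}

Let $V=U+\wV$, where $U\in\RR^d$ and $\wV$ is a centred, stationary, divergence-free Gaussian vector field on $\RR\times\RR^d$. Its matrix-valued spectral measure $\mathsf S$ is defined by
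$$
\EE\big[\wV(t,x)\otimes\wV(0,0)\big]=\int e^{i(\tau t+\zeta\cdot x)}\,\mathsf S(d\tau,d\zeta).
$$
We assume that
\begin{equation}
\label{EqMoment}
\int\big(1+|\tau|+|\zeta|\big)^{12}\operatorname{tr}\mathsf S(d\tau,d\zeta)<\infty.
\end{equation}
Then $V$ has a version of class $C^5$, whose $C^5$ norm on a unit ball has Gaussian tails. It grows at most logarithmically, so it generates a global flow $(\varphi_{ts})$ of volume preserving diffeomorphisms. Set
$$
X_t:=\varphi_{t0}(0),\qquad A_k:=\nabla\varphi_{k+1,k}(X_k)\in\SL_d,\qquad \theta_tV:=V(t+\cdot\,,X_t+\cdot\,).
$$
By incompressibility, the flow $(\theta_t)$ preserves the law of $V$; see \cite{PS76,Zir01}. The sequence $(A_k)_{k\in\ZZ}$ is thus stationary, and $\EE\log\|A_0^{\pm1}\|\leq\EE\|\nabla V(0,0)\|$. Oseledets' theorem provides Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$, with sum zero. They may be random.

Fix an arbitrarily large number $N$, and put
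$$
\mathsf w(\zeta):=|\zeta|^2\,(1+|\zeta|)^{-N}\,\Pi(\zeta).
$$

\begin{thm}
\label{ThmTime}
Assume that there are a non-empty open interval $I$ and a constant $c>0$ such that
\begin{equation}
\label{EqLower}
\mathsf S(d\tau,d\zeta)\geq c\,{\bf 1}_I(\tau)\,\mathsf w(\zeta)\,d\tau\,d\zeta.
\end{equation}
Then $\lambda_1>\lambda_2>\dots>\lambda_d$ almost surely. In particular $\lambda_1>0$. Moreover, for each $v\neq0$, one has almost surely
$$
\lim_{t\to+\infty}\frac1t\log\big|\nabla\varphi_{t0}(0)\,v\big|=\lambda_1.
$$
\end{thm}

Consider a covariance of the form $R(t)\,C(x)$, where the spectral measure of $C$ dominates a positive multiple of $\mathsf w$. If $R$ is integrable and non-zero, its Fourier transform is continuous and positive somewhere, so \eqref{EqLower} holds. The choices $R(t)=e^{-t^2}$ and $R(t)=(\sin t/t)^2$ are allowed. In both cases $V$ is an entire function of time.

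When $V$ does not depend on time we regard $\mathsf S$ as a measure on $\RR^d$, and we set
$$
\mcE:=\big\{|X_t|\to\infty\text{ as }t\to+\infty\text{ and as }t\to-\infty\big\},\qquad\vartheta:=\PP(\mcE).
$$
If $\mathsf S$ has no atom, the law of $V$ is ergodic under translations. Then $\vartheta$ is almost surely the volume fraction of the set of points of $\RR^d$ whose streamline escapes to infinity.

\begin{thm}
\label{ThmSteady}
Let $d\geq3$. Assume that $V$ is steady, that $\mathsf S$ has no atom, and that $\mathsf S(d\zeta)\geq c\,\mathsf w(\zeta)\,d\zeta$ for some $c>0$.
\begin{itemize}
\item[{\bf (i)}] If $\vartheta>0$, the flow $(\theta_t)$ is ergodic for $\PP(\,\cdot\,|\,\mcE)$. On $\mcE$, the Lyapunov exponents are deterministic, and consist of $0$ and of $d-1$ distinct numbers with sum zero. In particular $\lambda_1>0$ almost surely on $\mcE$.
\item[{\bf (ii)}] If $U\neq0$, and $\sigma^2$ is the variance of $V(0)\cdot U/|U|$, then
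$$
\vartheta\geq1-\exp\big(-|U|^2/2\sigma^2\big)>0,
$$
and $X_t/t\to U/\vartheta$ almost surely on $\mcE$.
\item[{\bf (iii)}] If $d=3$, the streamline of the origin is bounded with positive probability, so that $\vartheta<1$.
\end{itemize}
\end{thm}

\subsection{A criterion for simplicity}

The next definition isolates the property that we shall verify.

\begin{definition}
A Borel set $\mcN\subset(\SL_q)^\ZZ$ is \textbf{thin} if all its sections in the coordinate of index $0$ have zero Haar measure. A stationary sequence $B=(B_k)_{k\in\ZZ}$ in $\SL_q$ is \textbf{flexible} if $\PP(B\in\mcN)=0$ for every thin set $\mcN$.
\end{definition}

Equivalently, the conditional law of $B_0$ given $(B_k)_{k\neq0}$ is absolutely continuous. We use the following theorem of Ledrappier \cite{Led86}, which is also the linear case of the invariance principle of Avila and Viana \cite{AV10}.

\begin{thm}[\cite{Led86}]
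\label{ThmLedrappier}
Let $T$ be an invertible measure preserving map of a standard probability space. Let $\mathcal B$ be a $\sigma$-algebra with $T^{-1}\mathcal B\subset\mathcal B$, whose images $T^n\mathcal B$ generate the full $\sigma$-algebra. Let $M$ be a $\mathcal B$-measurable invertible random matrix, with $\log\|M^{\pm1}\|$ integrable, whose Lyapunov exponents over $T$ are almost surely all equal. Then any measurable family $(\mu_\omega)$ of probability measures on the projective space such that $M(\omega)_*\mu_\omega=\mu_{T\omega}$ almost surely is $\mathcal B$-measurable, up to a null set.
\end{thm}

Such an equivariant family always exists, by the Krylov--Bogolyubov argument \cite[Section 1.5]{Arn98}. The following consequence belongs to the line of simplicity criteria that goes back to \cite{GR85}.

\begin{prop}
\label{PropSimple}
The Lyapunov exponents of a flexible sequence with $\log\|B_0\|$ integrable are almost surely distinct.
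\end{prop}

\begin{Dem}
We work on the space of sequences, with the shift $T$. Conditioning on an invariant event preserves flexibility, so we may assume that the multiplicities of the exponents are deterministic. Suppose that an exponent $\lambda$ has multiplicity $l\geq2$, and let $E$ be its Oseledets space. Let $F$, $F'$, $S$ and $S'$ be the sums of the Oseledets spaces with exponents $\geq\lambda$, $>\lambda$, $\leq\lambda$ and $<\lambda$, respectively. The spaces $F,F'$ are functions of the past $(B_k)_{k<0}$, and the spaces $S,S'$ are functions of the future $(B_k)_{k\geq0}$. There are equivariant isomorphisms
$$
F/F'\simeq E\simeq S/S'.
$$
Take an equivariant family of probability measures on the projective space of $E$. Let $\mu^-$ and $\mu^+$ be its images on the projective spaces of $F/F'$ and $S/S'$.

Write the cocycle induced on $S/S'$ in orthonormal bases that depend only on the future. It has the single exponent $\lambda$, so Theorem \ref{ThmLedrappier} shows that $\mu^+$ is a function of the future. The same theorem, applied to $T^{-1}$ and to the inverse cocycle on $F/F'$, shows that $\mu^-$ is a function of the past.

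Consider now $(F,F',\mu^-)$ at time $0$ and $(S,S',\mu^+)$ at time $1$. These six objects are functions of $(B_k)_{k\neq0}$. Almost surely $B_0$ belongs to the set $\mcN_0$ of those $g\in\SL_q$ for which
$$
gF'\oplus S=gF\oplus S'=\RR^q,
$$
and for which the resulting isomorphism $F/F'\simeq gF\cap S\simeq S/S'$ sends $\mu^-$ to $\mu^+$.

Let $L\simeq\SL_l$ be a subgroup of $\SL_q$ that preserves $F$ and $F'$ and acts on $F/F'$ as the full special linear group. For each $g$, the set $\{\gamma\in L:g\gamma\in\mcN_0\}$ is empty or a coset of the stabiliser of $\mu^-$ in $L$. This stabiliser is closed. It is a proper subgroup, because $\SL_l$ preserves no probability measure on the projective space when $l\geq2$. It therefore has zero measure in $L$, and $\mcN_0$ has zero Haar measure by Fubini's theorem. So $B$ lies almost surely in a thin set, which is a contradiction.
\end{Dem}

\subsection{Localised perturbations}

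Let $\mcH$ be the Cameron--Martin space of $\wV$, and let $\langle\wV,h\rangle$ be the Paley--Wiener integral of $h\in\mcH$; see \cite{Bog98}. Given a linear injection $g\mapsto h_g$ from a Euclidean space into $\mcH$, one can write
\begin{equation}
\label{EqSplit}
V=V^\perp+h_g,
\end{equation}
where $g$ is independent of $V^\perp$ and has a density $\rho(g)$ proportional to $\exp(-\frac12\|h_g\|_\mcH^2)$. One has then
\begin{equation}
\label{EqRatio}
\rho(g+\xi)=\rho(g)\,\exp\Big(-\langle\wV,h_\xi\rangle-\tfrac12\|h_\xi\|_\mcH^2\Big).
\end{equation}

For a velocity field $V'$, let $\Phi_k(V',x)\in\RR^d\times\SL_d$ be the value and the derivative at $x$ of its flow from time $k$ to time $k+1$. Thus $\Phi_k(V,X_k)=(X_{k+1},A_k)$. The derivative of $\Phi_k(\,\cdot\,,X_k)$ at $V$ in the direction $h$ is the value at time $k+1$ of the solution $(\mathsf x,\mathsf a)\in\mathfrak a$ of the system
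\begin{equation}
\label{EqVariation}
\dot{\mathsf x}=\nabla V\,\mathsf x+h,\qquad\dot{\mathsf a}=[\nabla V,\mathsf a]+\nabla^2V\,\mathsf x+\nabla h,
\end{equation}
started from $0$ at time $k$. All the fields in this system are evaluated at $(t,X_t)$.

\begin{lem}
\label{LemLocal}
Let $B=(B_k)_{k\in\ZZ}$ be a sequence in $\SL_q$ that is a measurable function of $V$, and consider a decomposition \eqref{EqSplit}. Suppose that, on an event $O$, the map $g\mapsto(X_1,B_0)$ is a submersion near the actual value of $g$, and that $(B_k)_{k\neq0}$ coincides with a measurable function of $(V^\perp,X_1)$. Then $\PP\big(O\cap\{B\in\mcN\}\big)=0$ for every thin set $\mcN$.
\end{lem}

\begin{Dem}
Fix $V^\perp$. On $O\cap\{B\in\mcN\}$, the pair $(X_1,B_0)$ lies in a subset of $\RR^d\times\SL_q$ that is null by Fubini's theorem. The preimage of a null set under a submersion is null, and $g$ has a density.
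\end{Dem}

\begin{example}
Fields that are rough in time are the easy case. Replace \eqref{EqMoment} by the assumption that $V$ and its first three space derivatives are continuous. Assume also that $\mathsf S\geq c\,(1+|\tau|)^{-N}\mathsf w(\zeta)\,d\tau\,d\zeta$, as is typical of Ornstein--Uhlenbeck and fractional Ornstein--Uhlenbeck fields. Then $\mcH$ contains all smooth divergence-free fields with compact support in $(0,1)\times\RR^d$. Using the potentials $\Omega_\xi$, one can choose such a field so that $(h,\nabla h)(t,X_t)$ approximates any continuous $\mathfrak a$-valued function with compact support in $(0,1)$. By \eqref{EqVariation}, finitely many elements of a fixed countable dense family then make $g\mapsto(X_1,A_0)$ a submersion. These fields vanish at all other times, so Lemma \ref{LemLocal} shows that $(A_k)$ is flexible.
\end{example}

For a band-limited field, no non-zero element of $\mcH$ vanishes on a time interval, and this argument breaks down.

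%------------------------------------------------%
\section{Time-dependent flows}
\label{SectionTime}
%------------------------------------------------%

We assume \eqref{EqLower} in this section, and prove that $(A_k)$ is flexible. Since $V$ is real, \eqref{EqLower} also holds with $-I$ in place of $I$. Fix a real even Schwartz function $\psi$, with $\psi(0)=1$, whose Fourier transform is supported in $I\cup(-I)$. Translation and multiplication by a polynomial do not enlarge this support. If $\Omega(t,x)$ is an antisymmetric field whose time frequencies lie in $I\cup(-I)$, then \eqref{EqLower} gives
\begin{equation}
\label{EqCM}
\|\dv\Omega\|_\mcH\leq C\,\|\Omega\|_{L^2_tH^N_x}.
\end{equation}

All the estimates below are polynomial in a large parameter $m$. The constants $C$ may change from line to line, and may depend on the law of $V$ and on the exponents that have already been chosen. They never depend on $m$.

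\subsection{Returns of a trajectory}

We first show that the particle is unlikely to come back very close to its starting point. In dimension two it does cross its own path, so we must control tangencies.

\begin{lem}
\label{LemReturn}
There is a constant $C_0$ such that, for $m$ large, the event $\mcG_m$ defined by the two conditions below has probability at least $1-m^{-2}$.
\begin{itemize}
\item[(a)] The $C^3$ norm of $V$ on the space-time ball of radius $m^2$ centred at the origin is at most $\log m$.
\item[(b)] One has $|X_t|\geq m^{-C_0}\min(1,|t|)$ for all $|t|\leq2m$.
\end{itemize}
\end{lem}

\begin{Dem}
Condition (a) fails with probability at most $Cm^{2d+2}\exp(-(\log m)^2/C)$. When it holds, the trajectory stays well inside the ball for $|t|\leq3m$. The condition
\begin{equation}
\label{EqSpeed}
|V^1(0,0)|\geq m^{-3}
\end{equation}
fails with probability $O(m^{-3})$. Put $\delta:=m^{-4}$. Under (a) and \eqref{EqSpeed} we have $|\dot X^1_t|\geq m^{-3}/2$ for $|t|\leq\delta$, which gives (b) for these times.

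\smallskip

\emph{Step 1: no contact of second order.} Let $W:=\partial_tV+(V\cdot\nabla)V$ be the acceleration. Near time $0$, the first two coordinates of the trajectory describe a graph $x^2=f(x^1)$. The first two derivatives of $f$ at the origin are
$$
f_1=\frac{V^2}{V^1}(0,0),\qquad f_2=\frac{W^2V^1-W^1V^2}{(V^1)^3}(0,0).
$$
Define
$$
\Delta_1(t):=\big(V^2-f_1V^1\big)(t,0),\qquad\Delta_2(t):=\big(W^2-f_1W^1-f_2\,(V^1)^2\big)(t,0).
$$
Fix $t$ with $|t|\geq\delta$. Let $\chi$ be the divergence of a smooth compactly supported potential, equal to the second basis vector near the origin. Consider the fields
$$
e_i(t',x):=\psi(t'-t)\,P_i(t'-t)\,\chi(x),
$$
where $P_1(u):=(1+u/t)^2(1-2u/t)$ and $P_2(u):=u\,(1+u/t)^2$. By \eqref{EqCM}, their norms in $\mcH$ are at most $C\delta^{-3}$. They vanish to second order at $t'=0$, so adding $g_1e_1+g_2e_2$ to $V$ changes neither $f_1$ nor $f_2$. This operation adds $g_1$ to $\Delta_1(t)$, and adds $g_2+g_1\big(\partial_2V^2-f_1\partial_2V^1\big)(t,0)$ to $\Delta_2(t)$. In the decomposition \eqref{EqSplit} associated with $e_1,e_2$, the map $g\mapsto(\Delta_1(t),\Delta_2(t))$ is therefore affine with determinant one. The density of $g$ is at most $\|e_1\|_\mcH\|e_2\|_\mcH$. Hence, for every $\eta>0$,
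$$
\PP\big(|\Delta_1(t)|\leq2\eta,\ |\Delta_2(t)|\leq2\eta\big)\leq m^C\eta^2.
$$
Under (a) and \eqref{EqSpeed}, the functions $\Delta_i$ are $m^C$-Lipschitz on $[-2m,2m]$. We take a union bound over a net of $m^C/\eta$ times, and choose for $\eta$ a large negative power of $m$. We obtain that, outside an event of probability $O(m^{-3})$, conditions (a) and \eqref{EqSpeed} hold and
\begin{equation}
\label{EqContact}
\max\big(|\Delta_1(t)|,|\Delta_2(t)|\big)\geq\eta\qquad\text{for all }\ \delta\leq|t|\leq2m.
\end{equation}

\smallskip

\emph{Step 2: counting close returns.} Say that a time $s$ is regular if $\theta_sV$ satisfies (a), \eqref{EqSpeed} and \eqref{EqContact}. For $r>0$, say that $(s,t)$ is a close return if $s$ is regular, $\delta\leq|t-s|\leq2m$ and $|X_t-X_s|\leq r$. Let $\Sigma$ be the set of $s\in[0,1]$ that belong to a close return $(s,t)$. We claim that
\begin{equation}
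\label{EqSublevel}
|\Sigma|\leq m^C\sqrt r
\end{equation}
whenever $r\leq\ell$, where $\ell$ is a large negative power of $m$ chosen below.

Cover $[0,1]\times[-2m,2m+1]$ by squares of side $\ell$. Consider a square $J\times J'$ that contains a close return $(s_0,t_0)$. For $|s-s_0|\leq\delta$, the first two coordinates of $X_s$ describe the graph of a function $f$ whose first three derivatives are bounded by $m^C$. If $\ell$ is small enough, the function
$$
\Delta(t):=X^2_t-f(X^1_t)
$$
is defined on $J'$, and its first three derivatives are bounded by $m^C$ as well. Up to errors $m^Cr$, the numbers $\Delta'(t_0)$ and $\Delta''(t_0)$ equal $\Delta_1(t_0-s_0)$ and $\Delta_2(t_0-s_0)$, computed for the field $\theta_{s_0}V$. We choose $\ell$ so that $m^C\ell\leq\eta/4$. By \eqref{EqContact}, one of the functions $|\Delta'|$ and $|\Delta''|$ is then at least $\eta/2$ on the whole of $J'$.

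If $(s,t)\in J\times J'$ is a close return, then $|\Delta(t)|\leq m^Cr$. This confines $t$ to at most two intervals of length $m^C\sqrt r$. As $|X^1_s-X^1_t|\leq r$ and $|\dot X^1|\geq m^{-3}/2$ on $J$, it also confines $s$ to two such intervals. There are at most $m^C$ squares, so \eqref{EqSublevel} follows.

By stationarity, $\PP(0\in\Sigma)=\EE|\Sigma|$. Taking $r=m^{-C_0}$ with $C_0$ large makes this probability at most $m^{-3}$, and completes the proof of (b).
\end{Dem}

\subsection{Small eddies}

Let $\beta$ be a smooth radial function, supported in the unit ball, whose integral along any line through the origin equals $1$. Given a time $s$, a scale $r$, a centre $z$, a velocity $v$ and an amplitude $\xi\in\mathfrak a$, we call \textbf{eddy} the divergence-free field
\begin{equation}
\label{EqEddy}
e^\xi(t,x):=|v|\,\psi(t-s)\,\dv_y\big(\beta(y)\,\Omega_\xi(y-uv)\big),\qquad y=\frac{x-z}r,\quad u=\frac{t-s}r.
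\end{equation}
It is linear in $\xi$, and is supported at all times in the ball of radius $r$ centred at $z$. Its time dependence is that of $\psi(t-s)$ times a polynomial of degree at most two. If $r$ is a fixed negative power of $m$ and $|v|\leq m^2$, then, for every $q$,
\begin{equation}
\label{EqEddyBounds}
\|e^\xi\|_\mcH\leq m^C|\xi|,\qquad\|e^\xi(t,\cdot)\|_{C^3}\leq C_q\,m^C\big(1+|t-s|\big)^{-q}|\xi|,
\end{equation}
where the exponent $C$ does not depend on $q$.

\begin{lem}
\label{LemEddy}
There is a constant $C_1\geq C_0+1$ with the following property. Let $m$ be large, $r=m^{-C_1}$ and $s=k+\frac12$. Assume that $\theta_sV\in\mcG_m$, and that $(z,v)$ differs from $(X_s,\dot X_s)$ by at most $r^2$ in each coordinate. Then the linear map
$$
\mcJ_k:\ \xi\in\mathfrak a\longmapsto\frac d{d\epsilon}\Big|_{\epsilon=0}\Phi_k\big(V+\epsilon e^\xi,X_k\big)\in\mathfrak a
$$
is invertible, and $\|\mcJ_k^{-1}\|\leq m^C$.
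\end{lem}

\begin{Dem}
Until $C_1$ is chosen, the constants do not depend on it. By (b) we have $|v|\geq m^{-C_0}/2$. For $t\in[k,k+1]$, both $X_t$ and $z+(t-s)v$ can lie in the support of the eddy only when $|t-s|\leq T:=2m^{C_0}r$. For these times, (a) gives $|X_t-z-(t-s)v|\leq m^Cr^2$.

On the line $y=uv$, the divergence in \eqref{EqEddy} equals $\beta(uv)\,b$, where $\xi=(b,a)$. Its gradient in $y$ equals $\beta(uv)\,a$ plus a term that is linear in $\nabla\beta(uv)$, hence odd in $u$. Since $|v|\int\beta(uv)\,du=1$, we get
$$
\int_k^{k+1}e^\xi(t,X_t)\,dt=rb+O\big(m^Cr^2|\xi|\big),\qquad\int_k^{k+1}\nabla e^\xi(t,X_t)\,dt=a+O\big(m^Cr|\xi|\big).
$$
The integrals of the absolute values are $O(m^Cr|\xi|)$ and $O(m^C|\xi|)$, respectively.

The coefficients of the system \eqref{EqVariation} are $O(\log m)$, and its first equation does not involve $\mathsf a$. At time $s+T$ its solution therefore satisfies
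$$
\big(r^{-1}\mathsf x,\,\mathsf a\big)=\xi+O\big(m^Cr|\xi|\big).
$$
We choose $C_1$ so that the error is at most $|\xi|/2$. From time $s+T$ to time $k+1$ the system is homogeneous, and its propagator has an inverse of norm at most $m^C$.
\end{Dem}

\subsection{Correcting all the time steps at once}

We place one eddy in each unit time interval. Let $K$ be a large number, and set
$$
m_k:=K(1+|k|),\qquad r_k:=m_k^{-C_1},\qquad s_k:=k+\tfrac12.
$$
From now on the constants $C$ do not depend on $K$. The eddies must follow the trajectory, yet their parameters must not react to a small change of $V$. We achieve this by rounding at random. Let $(o_k)$ be independent uniform points of $[0,1]^{2d}$, independent of $V$, and define the \textbf{labels}
$$
(z_k,v_k):=r_k^2\,\Big\lfloor r_k^{-2}\big(X_{s_k},\dot X_{s_k}\big)+o_k\Big\rfloor\in r_k^2\,\ZZ^{2d}.
$$
Denote by $e_k^\xi$ the eddy with parameters $s_k,r_k,z_k,v_k$. Let $G_K$ be the event that the following three conditions hold for all $k\in\ZZ$.
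\begin{itemize}
\item[(G1)] One has $\theta_{s_k}V\in\mcG_{m_k}$.
\item[(G2)] Each coordinate of $r_k^{-2}(X_{s_k},\dot X_{s_k})+o_k$ is at distance greater than $m_k^{-2}$ from $\ZZ$.
\item[(G3)] One has $|\langle\wV,e\rangle|\leq m_k\|e\|_\mcH$ for every eddy $e$ with time $s_k$ and scale $r_k$, with $(z,v)\in r_k^2\ZZ^{2d}$ of norm at most $m_k^2$, and with amplitude in a fixed basis of $\mathfrak a$.
\end{itemize}
There are at most $m_k^C$ eddies in (G3). Each of the three conditions thus fails with probability $O(m_k^{-2})$, and
\begin{equation}
\label{EqGood}
\PP(G_K)\longrightarrow1\qquad\text{as }K\to\infty.
\end{equation}
By (G1), the label $(z_k,v_k)$ has norm at most $m_k^2$ on $G_K$.

Fix an integer $n\geq1$. For $\xi=(\xi_k)_{|k|\leq n}\in\mathfrak a^{2n+1}$, put
$$
h_\xi:=\sum_{|k|\leq n}e_k^{\xi_k},\qquad\|\xi\|:=\max_{|k|\leq n}\,m_k^Q\,|\xi_k|,
$$
where the exponent $Q$ is chosen below. We restart the perturbed particle from its unperturbed position at each integer time, and record the mismatch one unit of time later:
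$$
F_k(\xi):=\big(x-X_{k+1},\,\log(AA_k^{-1})\big)\in\mathfrak a,\qquad\text{where}\quad(x,A):=\Phi_k\big(V+h_\xi,X_k\big).
$$
Write $F:=(F_k)_{|k|\leq n}$, and let $\mcJ$ be the block diagonal matrix whose blocks are the maps $\mcJ_k$ of Lemma \ref{LemEddy}.

\begin{prop}
\label{PropCorrection}
One can choose $Q$ so that, for $K$ large, the following holds on $G_K$, for every $n$ and every $\xi$ with $\|\xi\|\leq2$.
\begin{itemize}
\item[{\bf (i)}] For $|k|\leq n$, the trajectory of $V+h_\xi$ started from $X_k$ at time $k$ differs from $X$ on $[k,k+1]$ by at most $m_k^{-2}r_k^2$, in position and in velocity.
\item[{\bf (ii)}] One has $|\langle\wV,h_\xi\rangle|+\|h_\xi\|_\mcH^2\leq1$.
\item[{\bf (iii)}] The map $F$ is well defined, and $DF(\xi)=\mcJ\,(\mathrm{Id}+\mcR)$, with
$$
\sum_{j,k}m_k^Q\,m_j^{-Q}\,|\mcR_{kj}|\leq\frac12.
$$
Here $|\mcR_{kj}|$ is the sum of the absolute values of the entries of the block $\mcR_{kj}$.
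\end{itemize}
\end{prop}

\begin{Dem}
The constants $C$ in this proof depend on none of $Q,q,K,n$. We choose first $Q$ large compared with them, then $q$ large compared with $Q$, and finally $K$.

Point (ii) follows from (G3) and \eqref{EqEddyBounds}, because $\sum_km_k^{C-Q}$ tends to $0$ as $K\to\infty$.

Say that two distinct indices $j,k$ are \emph{near} if $|j|\leq m_k$ and $|k|\leq m_j$, and that they are \emph{far} otherwise. Far eddies are weak because $\psi$ decays. Near eddies will be harmless because the particle misses them.

Let $j,k$ be far, and put $L:=\max(|j|,|k|)$. Then $L>K$ and $m_jm_k\leq2L^3$, while $|t-s_j|\geq L/4$ for $t\in[k,k+1]$. So \eqref{EqEddyBounds}, used with a larger exponent, gives
\begin{equation}
\label{EqFar}
\sup_{t\in[k,k+1]}\big\|e_j^{\xi_j}(t,\cdot)\big\|_{C^3}\leq(m_jm_k)^{-q}\,|\xi_j|.
\end{equation}
Let $h^{(k)}$ be the sum of $e_k^{\xi_k}$ and of the eddies $e_j^{\xi_j}$ with $j$ far from $k$. On $[k,k+1]$, its $C^3$ norm in space is at most $m_k^{C-Q}$. By (G1), the $C^3$ norm of $V$ near this piece of the trajectory is at most $\log m_k$. Gronwall's lemma then shows that, for perturbations of this size, the trajectory, its velocity, the map $\Phi_k(\,\cdot\,,X_k)$ and the derivative of this map are $m_k^C$-Lipschitz functions of the perturbation, measured in the spatial $C^3$ norm. In particular, the trajectory of $V+h^{(k)}$ started from $X_k$ differs from $X$ by at most $m_k^{C-Q}$, in position and in velocity.

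Now let $j$ be near $k$. For $t\in[k,k+1]$ we have $\frac12\leq|t-s_j|\leq2m_j$. Condition (b) for $\theta_{s_j}V$ gives
$$
|X_t-z_j|\geq\tfrac12m_j^{-C_0}-\sqrt d\,r_j^2\geq3r_j.
$$
Also $m_j\leq K(1+m_k)\leq2m_k^2$, so that $m_k^{C-Q}\leq r_j$. The trajectory of $V+h^{(k)}$ thus stays at a positive distance from the support of every near eddy. It is therefore the trajectory of $V+h_\xi$, with the same Jacobian matrix. This proves (i), and shows that $F_k$ does not depend on $\xi_j$ when $j$ is near $k$.

The Lipschitz bounds above, together with \eqref{EqEddyBounds} and \eqref{EqFar}, give
$$
\big\|\partial_{\xi_k}F_k(\xi)-\mcJ_k\big\|\leq m_k^{C-Q},\qquad\big\|\partial_{\xi_j}F_k(\xi)\big\|\leq m_k^C\,(m_jm_k)^{-q}\quad\text{for }j\text{ far from }k.
$$
Since $\|\mcJ_k^{-1}\|\leq m_k^C$, the sum in (iii) is at most
$$
\sum_km_k^{C-Q}+\sum_{j,k}m_k^{C+Q-q}\,m_j^{-q},
$$
which tends to $0$ as $K\to\infty$.
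\end{Dem}

Point (iii) says that $\xi\mapsto\mcJ^{-1}F(\xi)-\xi$ is $\frac12$-Lipschitz on the ball $\{\|\xi\|\leq2\}$. Hence $F$ is injective on this ball. Since $F(0)=0$, the contraction principle also provides a number $\epsilon_K>0$, independent of $n$, with the following property. For each $\alpha\in\mathfrak{sl}_d$ with $|\alpha|\leq\epsilon_K$, there is a unique $\xi$ such that
\begin{equation}
\label{EqTarget}
\|\xi\|\leq1,\qquad F_0(\xi)=(0,\alpha),\qquad F_k(\xi)=0\quad\text{for }0<|k|\leq n.
\end{equation}
Finally, $\mcR$ is conjugate to a matrix whose entries have absolute values that sum to at most $\frac12$. The series of $\operatorname{tr}\log(\mathrm{Id}+\mcR)$ then gives
\begin{equation}
\label{EqDet}
\tfrac12\,|\det\mcJ|\leq|\det DF(\xi)|\leq2\,|\det\mcJ|\qquad\text{for }\|\xi\|\leq2.
\end{equation}

\subsection{The change of variables}

Let $\tau_\alpha$ be the map that replaces $A_0$ by $e^\alpha A_0$ and leaves all other variables unchanged. It preserves Haar measure.

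\begin{prop}
\label{PropQuasi}
Let $K$ be large. For all small enough $\alpha\in\mathfrak{sl}_d$, and every Borel function $\phi\geq0$ of the sequence $A=(A_k)_{k\in\ZZ}$, one has
$$
\EE\big[{\bf 1}_{G_K}\,\phi(\tau_\alpha A)\big]\leq8e\;\EE\big[\phi(A)\big].
$$
\end{prop}

\begin{Dem}
The constant and the range of $\alpha$ will not depend on $n$, so it suffices to treat a function $\phi$ of $(A_k)_{|k|\leq n}$. Fix the offsets $(o_k)$. The labels with $|k|\leq n$ take countably many values. Fix one such value $\mathbf p$ that occurs on $G_K$, and let $\Lambda$ be the event that the labels equal $\mathbf p$. The map $\xi\mapsto h_\xi$ built from $\mathbf p$ is now deterministic, and it is injective by \eqref{EqDet}. Use it in the decomposition \eqref{EqSplit}, and fix $V^\perp$. We view $\Lambda$ and $G_K$ as sets of values of $g\in\mathfrak a^{2n+1}$.

Consider the $C^1$ map
$$
Z:\ g\longmapsto\Big((X_k)_{-n\leq k\leq n+1,\;k\neq0},\ (A_k)_{|k|\leq n}\Big)\in\big(\RR^d\times\SL_d\big)^{2n+1},
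$$
between two manifolds of the same dimension. Differentiate the identities $(X_{k+1},A_k)=\Phi_k(V,X_k)$. The derivative of $\Phi_k$ with respect to $g$, at a frozen starting point, is found to be
$$
\big(dX_{k+1}-A_k\,dX_k,\ \ dA_k\,A_k^{-1}-M_k\,dX_k\big),
$$
for some linear map $M_k$. We have $dX_0=0$ and $\det A_k=1$, so these expressions are obtained from $dZ$ by a block triangular transformation with determinant $\pm1$. Thus $|\det DZ|$ equals the Jacobian of the maps $\Phi_k$ at frozen starting points. The growth of errors over long times has dropped out of the computation.

Take $g\in\Lambda\cap G_K$, let $\xi$ solve \eqref{EqTarget}, and put $g':=g+\xi$. The trajectory of $V+h_\xi$ from the origin passes through the same points $X_k$ as that of $V$, for $-n\leq k\leq n+1$. Hence $Z(g')=\tau_\alpha Z(g)$. By Proposition \ref{PropCorrection}(i) and (G2) the labels have not changed, so $g'\in\Lambda$.

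We compare the weights of $g$ and $g'$. By \eqref{EqRatio} and Proposition \ref{PropCorrection}(ii), we have $\rho(g')\geq e^{-1}\rho(g)$. Next, $|\det DZ(g)|=|\det DF(0)|$. The number $|\det DZ(g')|$ is the product of $|\det DF(\xi)|$ and of the Jacobian of the exponential map at $\alpha$, which lies in $[\frac12,2]$ for $\alpha$ small. By \eqref{EqDet}, both $g$ and $g'$ are regular points of $Z$, and
\begin{equation}
\label{EqWeights}
\frac{\rho(g)}{|\det DZ(g)|}\leq8e\,\frac{\rho(g')}{|\det DZ(g')|}.
\end{equation}

The map $g\mapsto g'$ is injective on $\Lambda\cap G_K$. Indeed, if $g_1'=g_2'$, then $Z(g_1)=Z(g_2)$ and $\|g_2-g_1\|\leq2$. The map $F$ associated with $g_1$ vanishes at $0$ and at $g_2-g_1$, so $g_1=g_2$.

The area formula and \eqref{EqWeights} now give
\begin{align*}
\int_{\Lambda\cap G_K}\phi\big(\tau_\alpha Z(g)\big)\,\rho(g)\,dg
&=\int\phi(\tau_\alpha z)\sum_{g\in\Lambda\cap G_K,\ Z(g)=z}\frac{\rho(g)}{|\det DZ(g)|}\;dz\\
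&\leq8e\int\phi(\tau_\alpha z)\sum_{g'\in\Lambda,\ Z(g')=\tau_\alpha z}\frac{\rho(g')}{|\det DZ(g')|}\;dz\\
&\leq8e\int_\Lambda\phi\big(Z(g)\big)\,\rho(g)\,dg,
\end{align*}
where the sums run over regular points. It remains to integrate over $V^\perp$, to sum over $\mathbf p$ and to integrate over the offsets.
\end{Dem}

\begin{Dem}[Proof of Theorem \ref{ThmTime}]
Let $\mcN$ be a thin set. By Fubini's theorem, $\PP(A\in\tau_\alpha\mcN)=0$ for almost every small $\alpha$. For such an $\alpha$, Proposition \ref{PropQuasi} applied to the indicator function of $\tau_\alpha\mcN$ gives $\PP\big(G_K\cap\{A\in\mcN\}\big)=0$. Letting $K\to\infty$ and using \eqref{EqGood}, we see that $A$ is flexible. By Proposition \ref{PropSimple} its exponents are distinct. Their sum is zero, so $\lambda_1>0$.

A vector $v\neq0$ fails to grow at rate $\lambda_1$ only if $A_0v$ lies in a proper subspace determined by $(A_k)_{k\geq1}$. This condition defines a thin set.
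\end{Dem}

%------------------------------------------------%
\section{Application: steady flows}
\label{SectionSteady}
%------------------------------------------------%

We work in this section under the assumptions of Theorem \ref{ThmSteady}, and write $\varphi_t$ for $\varphi_{t0}$. The Fourier transform of a smooth compactly supported divergence-free field vanishes at the origin and decays rapidly, so every such field belongs to $\mcH$. For each ball $D$ with rational centre and radius, fix a countable $C^1$-dense set $\mcH_D$ of smooth divergence-free fields with compact support in $D$.

\subsection{Chaos along escaping streamlines}

Since $A_kV(X_k)=V(X_{k+1})$, the direction of the flow is invariant, and $(A_k)$ cannot be expected to be flexible. We pass to the quotient by this direction. For $v\neq0$, let $\mathbf f(v)$ be a $d\times(d-1)$ matrix whose columns complete $v/|v|$ into a positively oriented orthonormal basis. Choose it smooth outside a closed half-line, which the vectors $V(X_k)$ almost surely avoid. The matrices
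$$
B_k:=\left(\frac{|V(X_{k+1})|}{|V(X_k)|}\right)^{\frac1{d-1}}\mathbf f\big(V(X_{k+1})\big)^{\mathsf T}\,A_k\;\mathbf f\big(V(X_k)\big)
$$
form a stationary sequence in $\SL_{d-1}$. As $\log|V(0)|$ is integrable, so is $\log\|B_0\|$, and $k^{-1}\log|V(X_k)|$ tends to $0$. The exponents of $(A_k)$ are therefore those of $(B_k)$, together with $0$.

\begin{prop}
\label{PropSteadyFlexible}
If $\vartheta>0$, the sequence $(B_k)$ is flexible under $\PP(\,\cdot\,|\,\mcE)$.
\end{prop}

\begin{Dem}
On $\mcE$, the streamline is a properly embedded curve on which $V$ does not vanish. There is thus a rational ball $D$ containing $X_{1/2}$ whose closure is visited only at times in $(0,1)$. We claim that the first variations of $(X_1,B_0)$, under divergence-free $C^1$ perturbations with compact support in $D$, fill $\RR^d\times\mathfrak{sl}_{d-1}$.

Choose a flow box around $X_{1/2}$, contained in $D$, with volume preserving coordinates $(y^1,y')$ in which $V=\partial_{y^1}$. We can assume that the streamline meets the box exactly along the axis $y'=0$. Let $\varrho$ be a smooth function of $y^1$ with small support and integral $1$. Given $(b,a)\in\RR^{d-1}\times\mathfrak{sl}_{d-1}$, let $\chi$ be a divergence-free field on $\RR^{d-1}$ with small support, equal to $b+ay'$ near $0$. It exists because $d-1\geq2$. Put
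$$
h:=\varrho(y^1)\,\big(0,\chi(y')\big).
$$
Crossing the box under $V+\epsilon h$ applies the time $\epsilon$ map of $\chi$ to $y'$. With $b=0$, the point $X_1$ does not move and we obtain all the variations of $B_0$. Varying $b$ moves $X_1$ in $d-1$ directions transverse to the streamline. Finally, Lemma \ref{LemExtension} provides a perturbation equal to $\varrho V$ on the axis, which moves $X_1$ along the streamline. This proves the claim.

By \eqref{EqVariation} and mollification, finitely many linearly independent elements of $\mcH_D$ already give all the variations. Consider the decomposition \eqref{EqSplit} associated with them. The map $g\mapsto(X_1,B_0)$ is a submersion near the actual value of $g$. Since $V=V^\perp$ outside $D$, the matrices $(B_k)_{k\neq0}$ can be computed from the backward orbit of $0$ and the forward orbit of $X_1$ under $V^\perp$. Up to a null set, $\mcE$ is thus covered by countably many events to which Lemma \ref{LemLocal} applies.
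\end{Dem}

\subsection{Uniqueness of the chaotic sea}

The past of one escaping streamline can be joined to the future of another by a local change of the field. This forces all of them to have the same statistics.

\begin{prop}
\label{PropErgodic}
If $\vartheta>0$, the flow $(\theta_t)$ is ergodic for $\PP(\,\cdot\,|\,\mcE)$.
\end{prop}

\begin{Dem}
Let $\phi$ be a bounded measurable function of the restriction of the field to a ball. Such functions are dense in $L^1$, so it suffices to show that the Birkhoff average of $\phi$ is constant on $\mcE$. Set
$$
\phi^\pm(V,x):=\lim_{T\to\pm\infty}\frac1T\int_0^T\phi\big(V(\varphi_t(x)+\cdot\,)\big)\,dt.
$$
By Birkhoff's theorem and stationarity, almost every $V$ has the property that $\phi^+(V,x)$ and $\phi^-(V,x)$ exist and are equal for almost every $x$. By the Cameron--Martin theorem, almost surely all the fields $V+h$, with $h$ in one of the sets $\mcH_D$, have this property too. Fix such a $V$. We show that $\phi^+(V,\cdot)$ is almost everywhere constant on the set of escaping points.

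Otherwise, there is a number $c$ such that the two invariant sets
$$
E_-:=\{x\text{ escaping}:\phi^+=\phi^-<c\},\qquad E_+:=\{x\text{ escaping}:\phi^+=\phi^->c\}
$$
have positive measure. Take a rational ball $D$ that meets both of them in positive measure. Let $P_-$ be the set of points of $E_-$ whose backward orbit avoids $\overline D$ and whose forward orbit enters $D$. Let $P_+$ be the set of points of $E_+$ whose forward orbit avoids $\overline D$ and whose backward orbit enters $D$. Every point of $E_-\cap D$ lies in $\varphi_n(P_-)$ for some integer $n$, so $P_-$ has positive measure. The same holds for $P_+$. Pick Lebesgue density points $y_-\in P_-$ and $y_+\in P_+$.

The orbit of $y_-$, followed forward to a point of $D$, and the orbit of $y_+$, followed backward to a point of $D$, are two disjoint embedded arcs. As $d\geq3$, they can be joined inside $D$. We obtain an embedded $C^3$ arc $\gamma:[0,T]\to\RR^d$ from $y_-$ to $y_+$, with non-zero speed, such that $\dot\gamma-V(\gamma)$ is supported in a compact sub-arc contained in $D$. Lemma \ref{LemExtension} gives a divergence-free field $h\in C^1_c(D)$ for which $\gamma$ is an orbit of $V+h$.

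The time $T$ map $\varphi_T^h$ of $V+h$ is a $C^1$ diffeomorphism that sends $y_-$ to $y_+$. It preserves density points, so
$$
\big|P_-\cap(\varphi_T^h)^{-1}(P_+)\big|>0.
$$
The maps $\varphi^h_T$ preserve volume and depend continuously on $h$, so this inequality is stable under small $C^1$ changes of $h$. We may therefore take $h\in\mcH_D$.

Let $x$ belong to the set above. Under $V+h$, its past is that of an orbit of $V$ in $E_-$, and its future after time $T$ is that of an orbit of $V$ in $E_+$. Both go to infinity, where $V+h=V$. Hence $\phi^-(V+h,x)<c<\phi^+(V+h,x)$ on a set of positive measure, which contradicts the choice of $V$.

The constant value of $\phi^+(V,\cdot)$ on the escaping points is a translation invariant function of $V$, so it is deterministic. By stationarity, $\phi^+(V,0)$ takes this value almost surely on $\mcE$.
\end{Dem}

\subsection{Size of the chaotic sea}

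We can now complete the description of the flow.

\begin{Dem}[Proof of Theorem \ref{ThmSteady}]
Point (i) follows from Propositions \ref{PropSimple}, \ref{PropSteadyFlexible} and \ref{PropErgodic}.

For (ii), Birkhoff's theorem shows that $X_t/t$ converges, as $t\to\pm\infty$, to the conditional expectation $\overline V$ of $V(0)$ given the invariant $\sigma$-algebra. The streamline escapes when $\overline V\neq0$, so $\overline V=0$ outside $\mcE$ and $\EE\big[V(0)\,{\bf 1}_{\mcE^c}\big]=0$. Suppose that $\vartheta<1$. The centred Gaussian variable $Y:=-\wV(0)\cdot U/|U|$ then has conditional mean $|U|$ given $\mcE^c$. Jensen's inequality gives, for every $l>0$,
$$
(1-\vartheta)\,e^{l|U|}\leq\EE\big[e^{lY}\big]=e^{l^2\sigma^2/2}.
$$
The choice $l=|U|/\sigma^2$ yields the lower bound on $\vartheta$. By ergodicity $\overline V$ is constant on $\mcE$. Since $\EE\overline V=U$, this constant is $U/\vartheta$.

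For (iii), take cylindrical coordinates $(R,\omega,z)$ in which the origin lies on the circle $\{R^2=2,\ z=0\}$. The volume form is standard in the coordinates $(R^2/2,\omega,z)$. Put $H:=(R^2/2-1)^2+z^2$. Consider the field with $\dot\omega=1$ whose component in the plane $(R^2/2,z)$ is Hamiltonian, with Hamiltonian $H^2$. Multiplying it by a cut-off function of $H$ gives a smooth compactly supported divergence-free field $V_0$. Near the circle, the return map of $V_0$ to a meridian plane is an integrable twist map.

On a large ball, $V_0-U$ coincides with an element of $\mcH$. So $V$ is as close as we wish to $V_0$ on this ball, in the $C^5$ norm, with positive probability. Its return map is then a $C^5$-small perturbation of the twist map, defined on a disc, which preserves the flux of $V$. By the invariant curve theorem for conservative twist maps of finite smoothness \cite{Her83}, such a map has an invariant curve close to a given circle with rotation number of constant type. The streamlines through this curve bound an invariant solid torus that contains the origin.
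\end{Dem}

%------------------------------------------------%
\section{Appendix}
%------------------------------------------------%

The following construction was used twice in Section \ref{SectionSteady}.

\begin{lem}
\label{LemExtension}
Let $d\geq3$, and let $\Gamma\subset\RR^d$ be a compact embedded $C^3$ arc. Let $b:\Gamma\to\RR^d$ be a $C^2$ map supported in a compact sub-arc $\Gamma_0$ that does not contain the ends of $\Gamma$. For every neighbourhood $O$ of $\Gamma_0$, there is a divergence-free field $h\in C^1_c(O)$ such that $h=b$ on $\Gamma$.
\end{lem}

\begin{Dem}
Let $\pi$ be the nearest point projection on $\Gamma$, which is $C^2$ near $\Gamma_0$. Let $P$ be the field of orthogonal projections on the normal spaces of $\Gamma$. The matrix $(d-1)\,\mathrm{Id}-P$ is invertible because $d\geq3$. Put $\widetilde b:=\big((d-1)\,\mathrm{Id}-P\big)^{-1}b$ and
$$
\Omega^{ij}(x):=\chi(x)\,\Big(\widetilde b^{\,i}(\pi x)\,(x-\pi x)^j-\widetilde b^{\,j}(\pi x)\,(x-\pi x)^i\Big),
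$$
where $\chi$ is a smooth function equal to $1$ near $\Gamma_0$, supported in a small neighbourhood of $\Gamma_0$ contained in $O$. On $\Gamma$, the map $x\mapsto x-\pi x$ vanishes and has derivative $P$. The field $h:=\dv\Omega$ therefore equals $(\operatorname{tr}P)\,\widetilde b-P\widetilde b=b$ there.
\end{Dem}

\end{document}
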